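\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb E}
\newcommand{\Zn}{\mathbb Z_L^d}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\sG}{\mathsf G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fd}{\mathfrak d}
\newcommand{\av}[1]{\langle #1\rangle}

\title[A short proof of delocalization]{A Short Proof of Delocalization for Non-Mean-Field\\ Random Matrices in Dimensions $d\ge3$}
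\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dubova, Yang, Yau and Yin proved that the bulk eigenvectors of $N\times N$ Gaussian band matrices in dimensions $d\ge3$ are delocalized when the bandwidth $W$ is at least a small power of $N$ and the coupling $g$ between blocks is at least $W^{-d/2+\fd}$. We give a short, self-contained proof. It needs only $g^2W^d\ge C(\log N)^{15}$, and it covers the block Anderson model at the same time. It uses no loop hierarchy, no diagrammatic expansion and no spatial decay estimate for the random resolvent. These are replaced by one identity, which shows that the errors in the two-resolvent flow are small in a norm for which the linearized flow is a contraction. We also recover quantum unique ergodicity and bulk universality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Anderson \cite{And} showed that disorder can trap a quantum particle, and it has proved much harder to show that weak disorder fails to do so. Random band matrices are a standard model for this question. They are Hermitian matrices indexed by a $d$-dimensional torus with $N$ sites, whose entries vanish beyond distance $W$. Their bulk eigenvectors are expected to be extended if $W\gg\sqrt N$ for $d=1$ \cite{FM}, if $W\gg\sqrt{\log N}$ for $d=2$, and for all large $W$ if $d\ge3$.

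Yau and Yin \cite{YY} proved delocalization for $d=1$ and $W\ge N^{1/2+c}$ by analyzing a hierarchy of traces of products of resolvents, called loops. See \cite{ER} for general entries and \cite{Dro} for localization. For $W\ge N^c$, the case $d=2$ was settled in \cite{D2}. After earlier work in high dimensions \cite{YYY,XYYY}, the case $d\ge3$ was settled by Dubova, Yang, Yau and Yin \cite{D3}. Their theorem allows a coupling between blocks as small as $W^{-d/2+\fd}$, and the exponent $d/2$ is optimal by \cite{PSSS}. Their proof follows loops of every length and the pointwise decay of the 2-loop. That decay in turn requires diagrammatic expansions of arbitrarily high order.

Two later developments are close to this paper. For $d=2$, Lai and Yang \cite{LY} closed the flow on loops of length at most two by controlling operator and Hilbert--Schmidt norms of resolvent blocks, and reached polylogarithmic bandwidths. Their argument still tracks a spatial profile. They predict a simpler proof with polylogarithmic bandwidth for $d\ge3$, and leave it to future work. For the Anderson model in $d\ge3$, the preprint \cite{OAI} avoids pointwise decay by studying the graph Laplacian with weights $|G_{xy}|^2$ and the $\ell^2$ norms of the rows of these weights. Yang and Yin \cite{YaYi} develop this method in finite volume, and our description of \cite{OAI} relies on their Section 1.2. In that method the weights are symmetric, one follows the pseudoinverse of the random Laplacian, and one resets a random diagonal correction to the spectral parameter at each dyadic scale.

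Here we give a short proof of the delocalization theorem \cite[Theorem 2.1]{D3} in its whole range of parameters, with powers of $\log N$ in place of powers of $N$. The proof ends in Section \ref{sec:4}. Section \ref{sec:que} adds quantum unique ergodicity (QUE) and bulk universality. We do not reprove the decay in $|x-y|$ in the local law of \cite[Theorem 2.2]{D3}, or the pointwise diffusion profile of \cite[Theorem 2.5]{D3}. None of our three conclusions needs them.

\medskip
We now explain the argument. Let $A_{ab}$ be the normalized sum of $|G_{xy}|^2$ over $x$ in block $a$ and $y$ in block $b$. Along the usual flow, in which the imaginary part $\eta_t$ of the spectral parameter decreases,
\[
\dd A=ASA\,\dd t+\text{errors},
\]
where $S$ is the variance profile. Let $K$ solve this equation without errors. The local law follows from a bound on the entries of $A$. By the equation and Cauchy--Schwarz, it suffices to bound the rows and columns of $A$ in $\ell^2$. By the equation and Gr\"onwall's inequality, it then suffices to prove $\|A-K\|\ll(\eta_t\log N)^{-1}$ in operator norm.

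The obstacle is that the linearized equation can amplify an error made at time $s$ by $(\eta_s/\eta_t)^2$, while we can afford only one power. We therefore measure errors against the Dirichlet form of $K$. In this norm the linearized evolution is a contraction. The Dirichlet form of $A$ at a test function $f$ is a multiple of $\|[G,f]\|_{\HS}^2$. Lemma \ref{lem:key} writes the whole drift error as a sum of terms containing a commutator or a difference of \emph{each} test function, so Cauchy--Schwarz bounds it. This includes the light-weight term, which forced the expansions in \cite{D3}. The identity holds for the unmodified flow and for nonsymmetric $A$, as complex entries require. To our knowledge it is new. The geometry of the torus enters through a single number, the diagonal Green's function of a random walk.

The other ingredients have precedents. The flow and the equation for $A$ come from \cite{SW,DY,YY}. Block operator norms and Haar concentration are used as in \cite{LY}. The use of a Laplacian and of row norms in place of pointwise decay appears in \cite{OAI,YaYi}. Step 1 below is the moment method of \cite{HKR} with a cutoff. Everything we need from these works is proved here.

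\medskip
\noindent{\bf Notations.}
Set $\ph=\log N$. The constants in $\lesssim$ and $\asymp$ depend only on $d$ and on the fixed constants in the hypotheses. Inequalities between Hermitian matrices are meant as quadratic forms. An event holds with high probability (w.h.p.) if its probability is at least $1-N^{-D}$ for every fixed $D$ and all large $N$, uniformly in the other parameters. For vectors, $|f|$ is the Euclidean norm, $f\cdot h=\sum_af_ah_a$, and $fh$ is the pointwise product. The coordinate vectors are $e_a$, and $\one=\sum_ae_a$. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_{\max}$ is the largest modulus of an entry. Negative powers of a Laplacian are taken on $\one^\perp$ and extended by zero.

\section{The model and main results}

Divide $\mathbb Z_{WL}^d$ into cubes $[a]$ of side $W$, indexed by $a\in\Zn$. Put $n=W^d$ and $N=nL^d$, and let $P_a$ be the projection onto $[a]$. A function $f$ on $\Zn$ also denotes the corresponding diagonal matrix, which on $\mathbb C^N$ is $\sum_af_aP_a$. For an $N\times N$ matrix $X$, let $X_{[ab]}$ be its $n\times n$ blocks and let $\av X=n^{-1}\tr X$.

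Let $\Psi$ be the adjacency matrix of $\Zn$, with multiple edges counted if $L\le2$. Let $S$ be a symmetric, translation invariant stochastic matrix on $\Zn$. We study
\[
H=\gamma\Psi\otimes I_n+V,\qquad \E|V_{xy}|^2=n^{-1}S_{ab}\quad(x\in[a],\ y\in[b]).
\]
The entries of the Hermitian matrix $V$ are centered Gaussians, independent up to symmetry, real on the diagonal and circular complex off it. The two models of \cite{D3} are
\[
\text{band matrix: }\ \gamma=0,\ S=\frac{1+g^2\Psi}{1+2dg^2};\qquad\quad
\text{block Anderson model: }\ \gamma=g,\ S=1 .
\]
We assume that the Laplacian $\mathcal L=1-S+\gamma^2(2d-\Psi)$ is invertible on $\one^\perp$ and that, for a constant $\kappa>0$ and some $R=R_N$,
\begin{equation}\label{ass}
S_{00}\ge\kappa,\qquad 0\le\gamma\le\kappa^{-1},\qquad (\mathcal L^{-1})_{00}\le R,\qquad 1\le R\le n\ph^{-15}.
\end{equation}
In both models, $\mathcal L\asymp g^2(2d-\Psi)$ when $g\le\fd^{-1}$. Fourier expansion then gives, for $d\ge3$,
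\begin{equation}\label{Rg}
(\mathcal L^{-1})_{00}\lesssim g^{-2}L^{-d}\sum_{k\in\mathbb Z^d,\ 0<\|k\|_\infty\le L/2}\frac{L^2}{|k|^2}\lesssim g^{-2}.
\end{equation}
So we may take $R\asymp g^{-2}$, and \eqref{ass} holds for small $\kappa$ once $g^2W^d\ge C\ph^{15}$. For $d=2$ and $d=1$ the same computation gives $R\asymp g^{-2}\log(2L)$ and $R\asymp g^{-2}L$, and the results below apply there too.

\subsection{Main results}
Let $\lambda_k$ and $\psi_k$ be the eigenvalues and orthonormal eigenvectors of $H$. For $z=E+\ii\eta$ with $\eta>0$, put $G=(H-z)^{-1}$ and $\sG_{ab}=n^{-1}\tr G_{[ab]}$. Let $m=m(z)$ be the unique solution with $\im m>0$ of
\[
m=M_{00},\qquad M=(\gamma\Psi-z-m)^{-1}.
\]
It is analytic and extends continuously to the real line \cite{Bia}. Define
\[
\mathcal I=\{E:\im m(E)\ge\kappa\},\qquad
\mathbf D=\{z:E\in\mathcal I,\ \ph^{15}/N\le\eta\le1\},\qquad
B=B(\eta)=\frac1{R^{-1}+\eta}+\frac1{L^d\eta}.
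\]
On $\mathbf D$ we have $1/2\le B\le2n\ph^{-15}$. For the band matrix, $\im m(E)=\frac12\sqrt{4-E^2}$ on $[-2,2]$. For the block Anderson model, \cite{D3} describes the bulk by the distance to the spectral edges and uses a lower bound on $\im m$ there. We take that lower bound as the definition.

\begin{theorem}[Delocalization]\label{thm:deloc}
Under \eqref{ass}, w.h.p.\ we have $\|\psi_k\|_\infty^2\le2\ph^{15}/N$ for all $k$ with $\lambda_k\in\mathcal I$.

In particular, consider the band matrix with $d\ge3$, $W\ge N^{\mathfrak c}$ and $W^{-d/2+\fd}\le g\le\fd^{-1}$, for constants $\mathfrak c,\fd>0$. For all constants $\kappa_0,\nu,D>0$ and all large $N$,
\[
\mathbb P\Big(\max_{k:|\lambda_k|\le2-\kappa_0}\|\psi_k\|_\infty^2\le N^{-1+\nu}\Big)\ge1-N^{-D}.
\]
\end{theorem}

\begin{theorem}[Local law]\label{thm:ll}
Under \eqref{ass}, w.h.p.\ the following bounds hold for all $z\in\mathbf D$ simultaneously:
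\[
\|G-M\otimes I_n\|_{\max}^2\lesssim\ph^6B/n,\qquad\|\sG-M\|_{\max}\lesssim\ph^8B/n .
\]
\end{theorem}

\begin{proof}[\bf Proof of Theorem \ref{thm:deloc}]
Take $\eta=\ph^{15}/N$ in the bound $|\psi_k(x)|^2\le\eta\im G_{xx}(\lambda_k+\ii\eta)$. Since $|m|\le1$, Theorem \ref{thm:ll} gives $|G_{xx}|\le2$. In the special case, $g^2W^d\ge N^{2\mathfrak c\fd}$. So for small $\kappa$, \eqref{ass} holds by \eqref{Rg}, and $[-2+\kappa_0,2-\kappa_0]\subset\mathcal I$.
\end{proof}

\begin{theorem}[Quantum unique ergodicity]\label{thm:que}
Assume \eqref{ass} and put $q_{ij}(a)=L^d\psi_i^*P_a\psi_j-\delta_{ij}$. For $E\in\mathcal I$, $a\in\Zn$ and $\ph^{15}\le N\eta\le(n/R)^{1/2}$,
\[
\E\sum_{i,j:\ \lambda_i,\lambda_j\in[E-\eta,E+\eta]}|q_{ij}(a)|^2\lesssim\ph^{23}\Big(\frac{(N\eta)^2R}{n}+\frac1{N\eta}\Big).
\]
\end{theorem}

In the setting of \cite[Theorem 2.3]{D3}, $N\eta=gW^{d/2-\e_0}$ with $0<\e_0<\fd/2$. Markov's inequality then bounds the probability that some $|q_{ij}(a)|$ in the window is at least $W^{-c}$ by $W^{-\min(2\e_0,\fd/2)+2c+\nu}$, for any $\nu>0$. By convexity the same holds for the average of $q_{ij}$ over any fixed set of blocks. This implies both estimates of that theorem, where $2\fd/5$ appears in place of $\fd/2$.

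\begin{theorem}[Bulk universality]\label{thm:univ}
Assume \eqref{ass} and $n/R\ge N^{\mathfrak a}$ for a constant $\mathfrak a>0$. Let $E\in\mathcal I$ and $\rho=\pi^{-1}\im m(E)$. For every fixed $k$ and $O\in C_c^\infty(\mathbb R^k)$,
\begin{equation}\label{sine}
\E\sum_{i_1,\dots,i_k\text{ distinct}}O\big(N\rho(\lambda_{i_1}-E),\dots,N\rho(\lambda_{i_k}-E)\big)\longrightarrow\int O(x)\det\Big[\frac{\sin\pi(x_i-x_j)}{\pi(x_i-x_j)}\Big]_{i,j=1}^k\dd x .
\end{equation}
\end{theorem}

The GUE has the same limit, so this gives \cite[Theorem 2.4]{D3}.

\subsection{Stochastic flow and 2-loops}
Fix $z\in\mathbf D$, and with it $m$, $M$ and $B$. Let $V_t$, $0\le t\le1$, be the Hermitian Brownian motion with $V_0=0$ and $V_1=V$. Put
\[
z_t=z+(1-t)m,\qquad G_t=(\gamma\Psi\otimes I_n+V_t-z_t)^{-1},\qquad \eta_t=\im z_t,\qquad\theta_t=\frac{\eta_t}{\im m}=\theta_0-t.
\]
Then $G_0=M\otimes I_n$ and $G_1=G(z)$. We often omit the index $t$. Lemma \ref{lem:det} below gives $\im m\asymp1$. Hence $\theta_t\asymp\eta_t\lesssim1$ and
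\[
\int_0^1\eta_s^{-1}\dd s\lesssim\ph,\qquad\int_0^t\eta_s^{-1-k}\dd s\lesssim\eta_t^{-k}\quad\text{for fixed }k>0.
\]
Define the function $\mathcal S[X]_a=\sum_bS_{ab}\av{P_bX}$, so that $\dd V\,X\,\dd V=\mathcal S[X]\dd t$. It\^o's formula gives
\begin{equation}\label{dG}
\dd G=G(w\,\dd t-\dd V)G,\qquad w=\mathcal S[G]-m .
\end{equation}
Write $G^+=G$, $G^-=G^*$, $w^+=w$ and $w^-=\bar w$. The 2-loops are
\[
A^\sigma_{ab}=\av{P_aGP_bG^\sigma},\qquad A:=A^-,\qquad A_{ab}=n^{-1}\|G_{[ab]}\|_{\HS}^2 .
\]
The loop $A^+$ is followed along the flow only for QUE. Test functions $f,h$ will always be real. From \eqref{dG},
\begin{equation}\label{dA}
\dd(f\cdot A^\sigma h)=f\cdot A^\sigma SA^\sigma h\,\dd t+\av{(w\,\dd t-\dd V)GhG^\sigma fG}+\av{(w^\sigma\dd t-\dd V)G^\sigma fGhG^\sigma}.
\end{equation}
For $\sigma=-$ the last two terms are complex conjugates.

Ward's identity $GG^*=G^*G=\eta_t^{-1}\im G$ shows that
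\begin{equation}\label{ward}
p:=A\one=A^\top\one=\theta_t^{-1}\one+u,\qquad u_a=\eta_t^{-1}\im(\sG_{aa}-m),\qquad Su=\eta_t^{-1}\im w .
\end{equation}
So the matrix $\cD=\diag(p)-A$ satisfies $\cD\one=\cD^\top\one=0$, and
\begin{equation}\label{dir}
2f\cdot\cD f=\sum_{a,b}A_{ab}(f_a-f_b)^2=n^{-1}\|[G,f]\|_{\HS}^2 .
\end{equation}

Consider a matrix martingale $\cM_t=\sum_j\int_0^tX_j\,\dd\mathsf b_j$ driven by independent real Brownian motions. We call $\mathsf v_t=\max\{\|\sum_jX_jX_j^*\|,\|\sum_jX_j^*X_j\|\}$ its \emph{rate}. The rate of a vector is the sum of the rates of its entries. The scalar $\av{\dd V\,X}$ has rate
\[
\fq(X)=n^{-3}\sum_{b,c}S_{bc}\|X_{[bc]}\|_{\HS}^2=\fq(X^*).
\]
We use the following continuous form of the matrix Freedman inequality \cite{Tro}.

\begin{lemma}\label{lem:mart}
Suppose $\cM$ has at most $N$ rows and columns, and $\int_0^1\mathsf v_t\,\dd t\le\varsigma^2$ for a deterministic $\varsigma>0$. Then $\sup_t\|\cM_t\|\le\ph\varsigma$ w.h.p.
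\end{lemma}
\begin{proof}
The Hermitian matrix $\widetilde\cM=\left(\begin{smallmatrix}0&\cM\\\cM^*&0\end{smallmatrix}\right)$ has the same rate, and its top eigenvalue is $\|\cM\|$. For Hermitian $X,Y$, the second derivative of $\tr e^Y$ in direction $X$ is $\int_0^1\tr(e^{sY}Xe^{(1-s)Y}X)\dd s\le\tr(e^YX^2)$. Hence $\exp(-\frac{r^2}2\int_0^t\mathsf v)\tr e^{r\widetilde\cM_t}$ is a positive supermartingale. With $r=\ph/\varsigma$, the maximal inequality bounds the failure probability by $2Ne^{-\ph^2/2}$.
\end{proof}

Call $t'\in[0,1]$ \emph{dyadic} if $\theta_{t'}/\theta_1\in\{1,2,4,\dots\}$. There are $O(\ph)$ dyadic times, and each $t$ has a dyadic $t'\ge t$ with $\theta_t\le2\theta_{t'}$. Suppose $\mathsf v_t\lesssim\varsigma^2\eta_t^{-1-k}$ up to a stopping time, where $k\in\{0,1,2\}$. Stopping also at each dyadic time, we find that w.h.p., up to that stopping time,
\begin{equation}\label{mart}
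\|\cM_t\|\lesssim\ph^{3/2}\varsigma\,\eta_t^{-k/2}.
\end{equation}

\subsection{Propagators}
We have $(A_0)_{ab}=|M_{ab}|^2$ and $(A_0^+)_{ab}=M_{ab}^2$. By \eqref{ward}, $Q_0=\theta_0A_0$ is stochastic. Define
\[
Q=Q_0S,\qquad\Theta_t=(\theta_0-tQ)^{-1},\qquad K_t=Q_0\Theta_t,\qquad\cN_t=\theta_t^{-1}(1-Q)\Theta_t,\qquad J_t=\cN_t^{-1/2}.
\]
These matrices are real, symmetric and translation invariant, so they commute. They satisfy
\[
K_0=A_0,\qquad\partial_tK=KSK,\qquad KS=Q\Theta,\qquad K_t\one=\theta_t^{-1}\one .
\]
The \emph{energy} of a test function is $\|f\|_t^2=f\cdot\cN_tf$. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:det}
The function $(\im m)^3$ is $\frac32$-Lipschitz on the closed upper half-plane, and $|m|\le1$. For $z\in\mathbf D$ and $0\le s\le t\le1$:
\begin{enumerate}
\item $\im m\asymp1$ and $|m'(z)|\lesssim1$. The matrices $M$, $M^{-1}$ and $(1-tA_0^+S)^{-1}$ have $\ell^\infty\to\ell^\infty$ norm $O(1)$.
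\item $((1-Q)^{-1})_{aa}\lesssim R$, \ $|\Theta_te_a|^2\lesssim B/\eta_t$, \ and \ $|\Theta_t(e_a-L^{-d}\one)|^2\lesssim R/\eta_t$.
\item $\eta_t^{-1}(1-S)\lesssim\cN_t\lesssim\eta_t^{-1}$, \ $\theta_t^{-1}-K_t\lesssim\cN_t$, \ and \ $J_t^2\le\theta_t+\theta_t^2(1-Q)^{-1}$.
\item $U_{s,t}=(\theta_t\Theta_t)^{1/2}(\theta_s\Theta_s)^{-1/2}$ satisfies $J_t\Theta_t=U_{s,t}J_s\Theta_s$ and $\|U_{s,t}\|\le1$. If $\theta_s\le2\theta_t$, then $\|U_{s,t}^{-1}\|\le2$.
\end{enumerate}
\end{lemma}

\subsection{Proof of the local law}
Set
\[
\Delta=A-\diag(u)-K=(\theta_t^{-1}-K)-\cD,\qquad\alpha=\ph^2B,\qquad\beta=\ph^6B,\qquad\e=\ph^2\beta/n\le2\ph^{-7}.
\]

\begin{theorem}\label{thm:flow}
For each $z\in\mathbf D$, w.h.p.\ the following bounds hold for all $t\in[0,1]$:
\begin{equation}\label{boot}
\|\sG-M\|_{\max}<\e,\qquad\max_{a,b}\|G_{[ab]}\|<\beta,\qquad\|J\Delta J\|<\ph^{-2},\qquad\|A\|_{\max}<\alpha .
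\end{equation}
\end{theorem}

\begin{proof}[\bf Proof of Theorem \ref{thm:ll}]
All quantities are $O(N^2)$-Lipschitz on $\mathbf D$, so by a union bound over a net it suffices to fix $z$. The averaged law is then part of \eqref{boot} at $t=1$.

Let $X$ be a traceless Hermitian $n\times n$ matrix and $\xi\in\mathbb C^n$ a standard Gaussian vector. Diagonalizing $X$ and using Bernstein's inequality gives $|\xi^*X\xi|\le\ph^2\|X\|_{\HS}$ and $|\xi|^2\ge n/2$ w.h.p. The vector $\xi/|\xi|$ is uniform on the sphere. By linearity and polarization, for any fixed $X$ and a Haar unitary $\mathsf U$, w.h.p.
\[
\|\mathsf UX\mathsf U^*-(n^{-1}\tr X)I_n\|_{\max}\lesssim\ph^2\|X\|_{\HS}/n .
\]
The law of $H$ is invariant under conjugation by $I\otimes\mathsf U$, with $\mathsf U$ independent of $H$. Taking $X=G_{[ab]}$ gives $\|G-\sG\otimes I_n\|_{\max}^2\lesssim\ph^4\alpha/n=\ph^6B/n$. Since $\e^2\le2\ph B/n$, the entrywise law follows.
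\end{proof}

The bounds \eqref{boot} hold at $t=0$. Let $\tau$ be the first time one of them fails, with $\tau=1$ if none does. We show that w.h.p., for all $t\le\tau$:

\smallskip
\noindent{\bf Step 1} (Block traces): $\|\sG-M\|_{\max}\lesssim\ph^{-1}\e$.

\noindent{\bf Step 2} (Block operator norms): $\max_{a,b}\|G_{[ab]}\|\lesssim\ph^{-1/2}\beta$.

\noindent{\bf Step 3} (Energy estimate): $\|J\Delta J\|\lesssim\ph^{-3}$.

\noindent{\bf Step 4} (Maximum estimate): $\|A\|_{\max}\lesssim\ph^{-1}\alpha$.

\smallskip
\noindent Then \eqref{boot} holds at $\tau$, which proves Theorem \ref{thm:flow}.

By continuity, the non-strict form of \eqref{boot} holds for $t\le\tau$. Together with Ward's identity it gives
\begin{equation}\label{apriori}
\|w\|_\infty\le\e,\qquad\|u\|_\infty\le\frac\e{\eta_t},\qquad\frac1n\|G^\pm P_a\|_{\HS}^2=p_a\lesssim\frac1{\eta_t},\qquad\|G^\pm P_a\|^2\le\frac\beta{\eta_t}.
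\end{equation}
Also $\|P_bTP_aG^\pm P_c\|_{\HS}\le\beta\|T_{[ba]}\|_{\HS}$ for any matrix $T$, so
\begin{equation}\label{qsum}
\sum_a\fq(TP_aG^\pm)\le n^{-3}\beta^2\|T\|_{\HS}^2 .
\end{equation}

\section{Steps 1 and 2: Estimates for resolvent blocks}

\subsection{Proof of Step 1}
Fix a deterministic time $t$ and put $X=1-M^{-1}\sG+tw\sG$. Since $M^{-1}=\gamma\Psi-z_t-tm$, the definition of $G$ gives
\[
X_{ab}=n^{-1}\tr(V_tG)_{[ab]}+t\,\mathcal S[G]_a\sG_{ab}.
\]
Fix $a,b$, and let $F$ be a bounded Lipschitz function of $V_t$. Apply Gaussian integration by parts to the first term of $\E[X_{ab}F]$. The derivative of $G$ cancels the second term, leaving
\begin{equation}\label{ibp}
\E[X_{ab}F]=\E[\partial_YF],\qquad Y_{[ca]}=tn^{-2}S_{ac}G_{[cb]}\quad(c\in\Zn).
\end{equation}
The other blocks of $Y$ vanish. Here $\partial_Y=\partial_{Y_1}+\ii\partial_{Y_2}$, where $Y=Y_1+\ii Y_2$ with $Y_1,Y_2$ Hermitian.

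Define a Lipschitz cutoff by
\[
\chi=\min\{1,(2-\Lambda)_+\},\qquad\Lambda=\max\Big\{\beta^{-1}\|A\|_{\max},\ \beta^{-1}\max_{c,c'}\|G_{[cc']}\|,\ \tfrac12\|\sG\|_{\max}\Big\}.
\]
On $\{\Lambda\le2\}$, each block of $G^\pm$ has operator norm $O(\beta)$ and Hilbert--Schmidt norm $O(\sqrt{n\beta})$. A product of three blocks therefore has operator norm $O(\beta^3)$, Hilbert--Schmidt norm $O(\beta^2\sqrt{n\beta})$ and trace $O(n\beta^2)$. Each block of $\partial_{Y_j}G=-GY_jG$ is a combination of such products, with coefficients of total size $O(n^{-2})$. Hence, almost everywhere on this set,
\[
|\partial_{Y_j}\Lambda|+\|\partial_{Y_j}\sG\|_{\max}+|\partial_{Y_j}X_{ab}|\lesssim(\beta/n)^2,\qquad|X_{ab}|\lesssim1 .
\]
With $F=\chi^{2k}X_{ab}^{k-1}\overline{X}_{ab}^{\,k}$, equation \eqref{ibp} gives
\[
\E|\chi X_{ab}|^{2k}\le Ck(\beta/n)^2\,\E|\chi X_{ab}|^{2k-2}\le\dots\le\big(Ck(\beta/n)^2\big)^k .
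\]
Taking $k=\lceil\ph^2\rceil$ shows that $\chi\|X\|_{\max}\lesssim\ph\beta/n=\e/\ph$ w.h.p.

If $t\le\tau$, then $\chi=1$. The definition of $X$ can be rewritten as
\[
\sG-M=tMwM-MX+tMw(\sG-M).
\]
By Lemma \ref{lem:det}(1), the entries of the last two terms are $O(\e/\ph+\e^2)=O(\e/\ph)$. Let $y$ be the diagonal of $\sG-M$. Then $w=Sy$, so the diagonal of $MwM$ is $A_0^+Sy$. Inverting $1-tA_0^+S$ gives $\|y\|_\infty\lesssim\e/\ph$. Substituting this back gives $\|\sG-M\|_{\max}\lesssim\e/\ph$.

Finally, take a union bound over $t\in N^{-30}\mathbb Z$. W.h.p.\ $V_t$ moves by at most $N^{-10}$ in norm between consecutive grid points, so $G_t$ moves by $O(N^{-8})$. Comparing each $t\le\tau$ with the preceding grid point completes Step 1. \qed

\subsection{Proof of Step 2}
By \eqref{dG} and \eqref{apriori}, the drift of $P_aGP_b$ has norm at most $\e\beta/\eta_t$. The two matrices that define its rate are
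\[
P_aG\,\mathcal S[GP_bG^*]\,G^*P_a\qquad\text{and}\qquad P_bG^*\,\mathcal S[G^*P_aG]\,GP_b .
\]
The functions $\mathcal S[GP_bG^*]=SAe_b$ and $\mathcal S[G^*P_aG]=SA^\top e_a$ are bounded by $\alpha$. So the rate is at most $\alpha\beta/\eta_t$, and \eqref{mart} gives
\[
\|G_{[ab]}\|\lesssim1+\ph\e\beta+\ph^{3/2}\sqrt{\alpha\beta}\lesssim\ph^{-1/2}\beta .
\]
This completes Step 2. \qed

\section{Step 3: Energy estimate for 2-loops}

The following exact identity is the main point of the proof. Write
\[
\nabla_{ab}f=f_a-f_b,\qquad v=Su,\qquad (r_f)_a=\sum_bS_{ab}u_b(f_b-f_a).
\]

\begin{lemma}\label{lem:key}
The matrix $\widetilde A=A-\diag(u)=\theta_t^{-1}-\cD$ satisfies
\[
\dd\widetilde A=\widetilde AS\widetilde A\,\dd t-\cF\,\dd t+\dd\cM,\qquad f\cdot\dd\cM\,h=2\re\av{\dd V\,G[G^*,h]fG},
\]
where
\begin{equation}\label{F}
\begin{split}
f\cdot\cF h={}&2\re\av{wG[G^*,h][f,G]}+(\cD^\top f)\cdot r_h+r_f\cdot\cD h\\
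&+\sum_{a,b}\Big(v_bA_{ab}+\tfrac12S_{ab}(p_ap_b-\theta_t^{-2})\Big)\nabla_{ab}f\,\nabla_{ab}h .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
We have $f\cdot\cD h=(fh)\cdot A\one-f\cdot Ah$. Applying \eqref{dA} to both terms gives
\begin{equation}\label{dD}
\dd(f\cdot\cD h)=\big[(fh)\cdot ASp-(A^\top f)\cdot SAh\big]\dd t+2\re\av{(w\,\dd t-\dd V)G[G^*,h]fG}.
\end{equation}
Substitute $Ah=ph-\cD h$, $A^\top f=pf-\cD^\top f$ and $ASp=p(Sp)-\cD v$. The square bracket becomes
\[
\tfrac12\sum_{a,b}S_{ab}p_ap_b\nabla_{ab}f\,\nabla_{ab}h-(fh)\cdot\cD v+(\cD^\top f)\cdot S(ph)+S(pf)\cdot\cD h-f\cdot\cD S\cD h .
\]
Now use $S(ph)=\theta_t^{-1}Sh+vh+r_h$, the same formula for $f$, and
\[
\theta_t^{-2}-\widetilde AS\widetilde A=\theta_t^{-2}(1-S)+\theta_t^{-1}(\cD S+S\cD)-\cD S\cD .
\]
The square bracket is then the sum of $f\cdot(\theta_t^{-2}-\widetilde AS\widetilde A)h$, the terms of \eqref{F} containing $r_f$, $r_h$ or $S_{ab}$, and
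\begin{equation}\label{bad1}
(vh)\cdot\cD^\top f+(vf)\cdot\cD h-(fh)\cdot\cD v .
\end{equation}

For the light-weight term, which is the term of \eqref{dD} containing $w$, write $fG=[f,G]+Gf$. The commutator gives the first term of \eqref{F}. By Ward's identity,
\[
G[G^*,h]G=\frac{GhG^*-G^*hG}{2\ii\eta_t}.
\]
Since $\im w=\eta_tv$ by \eqref{ward}, the remaining part is
\begin{equation}\label{bad2}
2\re\av{wG[G^*,h]Gf}=(vf)\cdot(A-A^\top)h=(vf)\cdot(\cD^\top-\cD)h .
\end{equation}
The sum of \eqref{bad1} and \eqref{bad2} is
\[
v\cdot\big(h\,\cD^\top f+f\,\cD^\top h-\cD^\top(fh)\big)=\sum_{a,b}v_bA_{ab}\nabla_{ab}f\,\nabla_{ab}h,
\]
because $(\cD^\top f)_b=\sum_aA_{ab}(f_b-f_a)$. This is the remaining term of \eqref{F}. The lemma follows from $\dd\widetilde A=\theta_t^{-2}\dd t-\dd\cD$.
\end{proof}

\begin{lemma}\label{lem:err}
For $t\le\tau$, we have $\|J\cF J\|\lesssim\e/\eta_t$, and $J\,\dd\cM\,J$ has rate $O(\ph^{-15}/\eta_t)$.
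\end{lemma}

\begin{proof}
Since $\Delta\one=\Delta^\top\one=0$, we have
\begin{equation}\label{factor}
\Delta=\cN^{1/2}(J\Delta J)\cN^{1/2}.
\end{equation}
So \eqref{boot} and Lemma \ref{lem:det}(3) give $f\cdot\cD f\lesssim\|f\|_t^2$. Let $f,h$ be images of real unit vectors under $J$, so that $\|f\|_t,\|h\|_t\le1$. By \eqref{dir} and Lemma \ref{lem:det}(3),
\[
n^{-1}\|[G^\pm,f]\|_{\HS}^2=\sum_{a,b}A_{ab}(\nabla_{ab}f)^2\lesssim1,\qquad\sum_{a,b}S_{ab}(\nabla_{ab}f)^2\lesssim\eta_t .
\]
With Cauchy--Schwarz and \eqref{apriori}, these imply $|\cD f|+|\cD^\top f|\lesssim\eta_t^{-1/2}$ and $|r_f|\lesssim\e\eta_t^{-1/2}$. The same bounds hold for $h$. We also have $\|wG\|+\|v\|_\infty\lesssim\e/\eta_t$ and $|p_ap_b-\theta_t^{-2}|\lesssim\e/\eta_t^2$. By Cauchy--Schwarz, every term of \eqref{F} is therefore $O(\e/\eta_t)$.

For the rate, put $T=G[G^*,h]$, so that $\|T\|_{\HS}^2\lesssim n/\eta_t^2$. Let $\phi_a=(1-Q)^{-1/2}e_a$. By the bound on $J^2$ in Lemma \ref{lem:det}(3), the vector $J\,\dd\cM\,h$ has rate at most
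\[
4\theta_t\sum_a\fq(TP_aG)+4\theta_t^2\sum_a\fq(T\phi_aG).
\]
The first sum is bounded by \eqref{qsum}. In the second, use $\|P_bT\phi_aGP_c\|_{\HS}\le\|P_bT\|_{\HS}\|\phi_aGP_c\|_{\HS}$ and
\[
\sum_a\|\phi_aGP_c\|_{\HS}^2=n\sum_b((1-Q)^{-1})_{bb}A_{bc}\lesssim nR/\eta_t .
\]
The rate of the vector is thus at most a constant times
\[
n^{-3}\|T\|_{\HS}^2\,\eta_t(\beta^2+nR)\lesssim\eta_t^{-1}\big(\beta^2/n^2+R/n\big)\lesssim\ph^{-15}/\eta_t .
\]
Taking the supremum over $h$ bounds one of the two norms in the rate of $J\,\dd\cM\,J$. Exchanging $G$ and $G^*$ transposes $\cD$, and hence $\cM$. So the same argument bounds the other norm.
\end{proof}

\begin{proof}[\bf Proof of Step 3]
Subtracting $\partial_tK=KSK$ from Lemma \ref{lem:key} gives
\[
\dd\Delta=(Q\Theta\Delta+\Delta Q\Theta+\Delta S\Delta-\cF)\dd t+\dd\cM,\qquad\Delta_0=0 .
\]
Since $\partial_t\Theta_t^{-1}=-Q$, the linear terms cancel in $\dd(\Theta^{-1}\Delta\Theta^{-1})$. Fix a dyadic time $t'$. Integrate, and multiply on both sides by $J_{t'}\Theta_{t'}$. By Lemma \ref{lem:det}(4), for $t\le\min(t',\tau)$,
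\[
U_{t,t'}J_t\Delta_tJ_tU_{t,t'}=\int_0^tU_{s,t'}J_s\big[(\Delta_sS\Delta_s-\cF_s)\dd s+\dd\cM_s\big]J_sU_{s,t'} .
\]
The matrices $U_{s,t'}$ are deterministic contractions. By \eqref{factor}, $\|J_s\Delta_sS\Delta_sJ_s\|\le\ph^{-4}\|\cN_s\|\lesssim\ph^{-4}/\eta_s$. Lemmas \ref{lem:err} and \ref{lem:mart} now bound the right side w.h.p.\ by a constant times
\[
\ph(\ph^{-4}+\e)+\ph^{3/2}\ph^{-15/2}\lesssim\ph^{-3}.
\]
Given $t\le\tau$, choose a dyadic $t'\ge t$ with $\theta_t\le2\theta_{t'}$, and use $\|U_{t,t'}^{-1}\|\le2$.
\end{proof}

\section{Step 4: Maximum estimate for 2-loops}\label{sec:4}

Let $\cE_t^\sigma=A_t^\sigma-A_0^\sigma-\int_0^tA_s^\sigma SA_s^\sigma\,\dd s$ be the accumulated error in \eqref{dA}.

\begin{lemma}\label{lem:rem}
W.h.p., for all $t\le\tau$, $\sigma=\pm$ and $b\in\Zn$,
\[
\|\cE_t^\sigma\|_{\max}\lesssim\ph\e\beta,\qquad|\cE_t^\sigma e_b|+|(\cE_t^\sigma)^\top e_b|\lesssim\e(\alpha/\eta_t)^{1/2},\qquad\|\cE_t^\sigma\|\lesssim\e/\eta_t .
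\]
\end{lemma}

\begin{proof}
Up to complex conjugation, each error term in \eqref{dA} has the form $\av{(w^\pm\dd t-\dd V)TfG_3}$, with $T=G_1hG_2$ and $G_1,G_2,G_3\in\{G,G^*\}$. Conjugation exchanges the roles of $f$ and $h$, so what follows also applies to the transpose.

Fix $h$, and regard this term as a vector indexed by $f=e_a$. By \eqref{apriori}, $\|fG_3\|_{\HS}^2\lesssim n|f|^2/\eta_t$. With $\mathfrak t^2=n^{-1}\|T\|_{\HS}^2$, the drift of the vector therefore has norm $O(\e\mathfrak t\eta_t^{-1/2})$. Its rate is at most $(\beta/n)^2\mathfrak t^2$ by \eqref{qsum}. For the single entry $f=e_a$, we may replace $T$ by $TP_a$. Ward's identity and \eqref{apriori} give
\[
\frac{\|G_1P_bG_2P_a\|_{\HS}^2}n\lesssim\frac{\beta^2}{\eta_t},\qquad
\frac{\|G_1P_bG_2\|_{\HS}^2}n=\frac{\|(\im G)_{[bb]}\|_{\HS}^2}{n\eta_t^2}\le\frac\alpha{\eta_t^2},\qquad
\frac{\|G_1hG_2\|_{\HS}^2}n\lesssim\frac{|h|^2}{\eta_t^3}.
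\]
These bound $\mathfrak t^2$ for an entry, a column and the whole matrix, respectively. Integrate the drift, and apply \eqref{mart} with $\ph^{3/2}\beta/n\le\e$.
\end{proof}

\begin{proof}[\bf Proof of Step 4]
By \eqref{apriori} and \eqref{factor}, $\|A-K\|\lesssim\ph^{-2}/\eta_t$ for $t\le\tau$. The time integral of this bound is $o(1)$. Let $\|f\|_{\ell^1}\le2$, and let $x_t$ be $A_tf$ or $A_t^\top f$. In the integral equation for $x_t$, split $AS$ as $Q\Theta+(A-K)S$, and likewise for $A^\top S$. Lemma \ref{lem:rem} and Gr\"onwall's inequality give
\begin{equation}\label{col}
|x_t|\lesssim1+\e(\alpha/\eta_t)^{1/2}+\int_0^t|\Theta_sx_s|\,\dd s .
\end{equation}
By \eqref{ward}, $\|x_s\|_{\ell^1}\lesssim1/\eta_s$. Lemma \ref{lem:det}(2) then gives $|\Theta_sx_s|\lesssim B^{1/2}\eta_s^{-3/2}$. Hence $|x_t|^2\lesssim B/\eta_t$. Using this for the rows and columns of $A$, we obtain
\[
(A_t)_{ab}\le1+\int_0^t|A_s^\top e_a|\,|A_se_b|\,\dd s+\|\cE_t^-\|_{\max}\lesssim\ph B+\ph\e\beta\lesssim\ph^{-1}\alpha .\qedhere
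\]
\end{proof}

This proves Theorem \ref{thm:flow}, and with it Theorems \ref{thm:ll} and \ref{thm:deloc}.

\section{Quantum unique ergodicity and bulk universality}\label{sec:que}

The reduction of QUE to a trace with two resolvents follows \cite{CES,XYYY}. The comparison argument for universality is a version of the one in \cite{XYYY}.

\subsection{Proof of Theorem \ref{thm:que}}
Run the flow for $z=E+\ii\eta$. Put $f=e_a-L^{-d}\one$ and
\[
\Gamma_t=\av{(\im G)f(\im G)f}=\tfrac12\re f\cdot(A-A^+)f=n^{-1}\eta_t^2\|G_1fG_2\|_{\HS}^2,
\]
where $G_1,G_2,G_3$ again denote elements of $\{G,G^*\}$. By the spectral theorem, the sum in Theorem \ref{thm:que} is at most $4(N\eta)^2\Gamma_1/n$. Our assumption on $\eta$ gives $B\le2n/(N\eta)$. So it suffices to prove
\begin{equation}\label{Gam}
\E\Gamma_1\lesssim\ph^7Z,\qquad Z:=R+\e^2B .
\end{equation}
We bound the drift of $\Gamma_t$ given by \eqref{dA}. The following estimates hold w.h.p.\ for all $t\le1$.

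\emph{Quadratic terms.} For $x=Af$ or $x=A^\top f$, we have $\one\cdot x=u\cdot f=O(\e/\eta_t)$. Separating the mean of $x$ and using Lemma \ref{lem:det}(2),
\[
|\Theta_tx|\lesssim R^{1/2}\eta_t^{-3/2}+\e L^{-d/2}\eta_t^{-2}\lesssim Z^{1/2}\eta_t^{-3/2}.
\]
So \eqref{col} gives $|x|^2\lesssim\ph^2Z/\eta_t$.

Next, $K^+_t=A_0^+(1-tSA_0^+)^{-1}$ solves $\partial_tK^+=K^+SK^+$ and has norm $O(1)$ by Lemma \ref{lem:det}(1). As long as $\|A^+-K^+\|\le\ph^{-2}/\eta_t$, Lemma \ref{lem:rem} and Gr\"onwall's inequality improve this bound to $O(\e/\eta_t)$. It therefore holds throughout, and $\int_0^1\|A_t^+\|\dd t\lesssim1$. A second application of Gr\"onwall's inequality gives $|A^+f|^2\lesssim1+\e^2\alpha/\eta_t$. Hence $|f\cdot A^\sigma SA^\sigma f|\lesssim\ph^2Z/\eta_t$ for both signs.

\emph{Light-weight terms.} These have the form $\av{w^\pm G_1fG_2fG_3}$. Let $\eta'=\eta/\e$, so that $\eta\le\eta'\le N\eta^2\le1$. Let $G'_t$ and $z_t'$ be the flow for $z'=E+\ii\eta'$, driven by the same $V_t$. By Lemma \ref{lem:det}(1), $|z_t-z_t'|\lesssim\eta'\le\im z'_t$, and so $\|G'G^{-1}\|\lesssim1$. Insert $G=G'+(z_t-z_t')GG'$, or its adjoint, in place of $G_2$.

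In the first resulting term, expand both copies of $f$ as $\sum_bf_bP_b$. Then use \eqref{apriori} for $G_1$ and $G_3$, and Theorem \ref{thm:flow} for the blocks of $G'$. In the second term, apply Cauchy--Schwarz between $G_2$ and $G_2'$. Since $B(\eta')\le R+\e B$, this gives
\[
|\av{w^\pm G_1fG_2fG_3}|\lesssim\frac{\e\ph^6B(\eta')}{\eta_t}+\frac{\e\eta'}{\eta_t^2}\Gamma_t\le\frac{\ph^6Z}{\eta_t}+\frac\eta{\eta_t^2}\Gamma_t .
\]

The martingale terms have mean zero, and on the exceptional event all drifts are at most $N^C$. Thus
\[
\partial_t\E\Gamma_t\le C\ph^6Z/\eta_t+C\eta\,\eta_t^{-2}\,\E\Gamma_t .
\]
Since $\Gamma_0\lesssim1$ and $\int_0^1\eta\,\eta_t^{-2}\dd t\lesssim1$, \eqref{Gam} follows. \qed

\subsection{Proof of Theorem \ref{thm:univ}}
Let $V^{\rm GUE}$ be an independent GUE matrix with entries of variance $1/N$. We use the following result of Landon, Sosoe and Yau \cite[Theorem 2.2 and the remark after it]{LSY}.

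\begin{quote}
Let $H'$ be deterministic and Hermitian with $\|H'\|\le N^C$, and put $\mathfrak m(\omega)=N^{-1}\tr(H'-\omega)^{-1}$. Suppose $\im\mathfrak m\asymp1$ for $|\re\omega-E|\le\ell$ and $\eta_*\le\im\omega\le10$, where $\eta_*\ge N^{-1+c}$ and $\ell\le N^{-c}$. Let $N^c\eta_*\le s_0\le N^{-c}\ell^2$. Then \eqref{sine} holds for $H'+\sqrt{s_0}V^{\rm GUE}$, uniformly in $H'$, with $\rho$ replaced by $\rho_{\rm fc}=\pi^{-1}\im m_{\rm fc}(E+\ii0)$. Here $m_{\rm fc}(z)=\mathfrak m(z+s_0m_{\rm fc}(z))$ and $\im m_{\rm fc}>0$.
\end{quote}

Set $s_0=N^{-1+\mathfrak a/7}$, $\eta_*=N^{-1+\mathfrak a/14}$, $\ell=N^{-1/4}$ and
\[
H(s)=\gamma\Psi\otimes I_n+\sqrt{1-s}\,V+\sqrt s\,V^{\rm GUE},\qquad0\le s\le s_0 .
\]

\emph{The endpoint.} Put $r=\sqrt{1-s_0}$ and $H'=\gamma\Psi\otimes I_n+rV$. Then $H'/r$ is our model with $\gamma/r$ in place of $\gamma$. Its function $\widetilde m$ satisfies $\widetilde m((z+s_0m(z))/r)=r\,m(z)$. Since $(\im\widetilde m)^3$ is Lipschitz, $\im\widetilde m(\omega)=\pi\rho+o(1)$ whenever $\omega=E+o(1)$. By Theorem \ref{thm:ll} and Lemma \ref{lem:det}(1), $H'$ satisfies the hypotheses above w.h.p. (The range $\frac12\le\im\omega\le10$ follows by comparing Poisson kernels.)

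To identify $\rho_{\rm fc}$, let $\omega=z+s_0m_{\rm fc}(z)$ with $z\to E$. The imaginary part of the equation for $m_{\rm fc}$ gives $s_0N^{-1}\tr|H'-\omega|^{-2}\le1$. By Cauchy--Schwarz, $|\omega-z|\le s_0^{1/2}$. Also $\im\omega>\eta_*$, since otherwise $s_0N^{-1}\tr|H'-\omega|^{-2}\gtrsim s_0/\eta_*$. The local law at $\omega$ now gives $\rho_{\rm fc}=\rho+o(1)$. So \eqref{sine} holds for $H(s_0)$.

\emph{The comparison.} Each $H(s)$ satisfies \eqref{ass} with $\kappa/2$ and $2R$, and has the same $m$ as $H$. By inclusion--exclusion and approximation by product test functions, it suffices to compare the expectations of
\[
F=\prod_{l=1}^k\tr\phi_l(H(s)),\qquad\phi_l(x)=O_l(N\rho(x-E)),\quad O_l\in C_c^\infty(\mathbb R),
\]
at $s=0$ and $s=s_0$. Gaussian interpolation gives $\partial_s\E F=\frac12\sum_{x,y}(N^{-1}-\E|V_{xy}|^2)\,\E\,\partial_{xy}\partial_{yx}F$, where $\partial_{xy}$ differentiates in the $(x,y)$ entry. The two derivatives fall on different factors or on the same one. Up to constants and undifferentiated factors, the resulting terms are
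\begin{equation}\label{two}
\frac1N\sum_{i,j}\phi_l'(\lambda_i)\phi_{l'}'(\lambda_j)\,\frac{q_{ij}\cdot Sq_{ji}}{L^d}
\qquad\text{and}\qquad
\frac1N\sum_{i,j}\frac{\phi_l'(\lambda_i)-\phi_l'(\lambda_j)}{\lambda_i-\lambda_j}\,\frac{q_{ii}\cdot Sq_{jj}}{L^d}.
\end{equation}
Here $\lambda_i$ and $q_{ij}$ refer to $H(s)$, and we used $\sum_aq_{ij}(a)=0$.

Choose $C$ so that all $\phi_l$ are supported within $C/N$ of $E$. Put
\[
I=\{i:|\lambda_i-E|\le C/N\},\qquad\mathcal Q=L^{-d}\sum_{i,j\in I}\sum_a|q_{ij}(a)|^2 .
\]
By Theorem \ref{thm:ll}, w.h.p.\ $\sum_{j:|\lambda_j-E|\le y}(1+|q_{jj}(b)|)\lesssim Ny$ for all $b$ and all $y\ge\ph^{15}/N$. Hence
\[
|I|+\max_b\sum_j\frac{|q_{jj}(b)|}{1+N|\lambda_j-E|}\lesssim\ph^{15}.
\]
The divided difference in \eqref{two} vanishes unless $i$ or $j$ lies in $I$. For $i\in I$ it is $O(N^2/(1+N|\lambda_j-E|))$. So the two terms in \eqref{two} are $O(N\mathcal Q)$ and $O(\ph^CN\mathcal Q^{1/2})$, and the undifferentiated factors are $O(\ph^C)$. Theorem \ref{thm:que} with $N\eta=(n/R)^{1/3}$ gives $\E\mathcal Q\lesssim\ph^{23}N^{-\mathfrak a/3}$. Thus $\E F$ changes by at most $\ph^Cs_0N^{1-\mathfrak a/6}=o(1)$. \qed

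\appendix
\section{Proofs of the deterministic estimates}

\begin{proof}[\bf Proof of Lemma \ref{lem:det}]
Let $\zeta=z+m$. The matrix $M$ is symmetric, and $\im M=(\im\zeta)MM^*$ gives
\begin{equation}\label{wardM}
\sum_b|M_{0b}|^2=\frac{\im m}{\eta+\im m}<1 .
\end{equation}
So $|m|\le1$. Differentiating the equation for $m$ gives $m'=\mu/(1-\mu)$, where $\mu=\sum_bM_{0b}^2$. By \eqref{wardM}, $|\mu|\le1$ and $\re\mu\le1-2(\im m)^2$. Hence $|m'|\le\frac12(\im m)^{-2}$, which proves the Lipschitz bound (compare \cite{Bia}).

(1) For $E\in\mathcal I$ we have $\|M(E)\|\ge\kappa$, so $|E|\lesssim1$. This bounds $M^{-1}$ on $\mathbf D$. The Lipschitz bound gives $\im m\ge\kappa/2$ for small $\eta$, and \eqref{wardM} gives $\im m\ge\eta\|M^{-1}\|^{-2}$ for the remaining $\eta$. So $\im m\asymp1$ and $|m'|\lesssim1$.

The matrix $X=|\gamma\Psi-\zeta|^2$ has range two and spectrum in some $[c,C]$, and
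\[
M=(\gamma\Psi-\bar\zeta)\,C^{-1}\sum_{k\ge0}(1-X/C)^k .
\]
The $k$-th term has range at most $2k+1$, so its $\ell^\infty\to\ell^\infty$ norm is $O((k+1)^{d/2}(1-c/C)^k)$. This bounds $M$.

Finally, $A_0^+S-m^2S_{00}$ has $\ell^\infty\to\ell^\infty$ norm at most $1-|m|^2S_{00}$ by \eqref{wardM}, and
\[
|1-tm^2S_{00}|-t(1-|m|^2S_{00})\ge1-t+2tS_{00}(\im m)^2\gtrsim1 .
\]
A Neumann series bounds $(1-tA_0^+S)^{-1}$.

(2) We have $Q_{ab}\ge|m|^2S_{ab}$ and $Q_{ab}\ge\kappa(Q_0)_{ab}$. Comparing Dirichlet forms gives
\begin{equation}\label{cmp}
1-S\lesssim1-Q,\qquad1-Q_0\lesssim1-Q .
\end{equation}
Since $[\gamma\Psi,f]=-M^{-1}[M,f]M^{-1}$,
\[
\gamma^2f\cdot(2d-\Psi)f\le\|[\gamma\Psi,f]\|_{\HS}^2\lesssim\|[M,f]\|_{\HS}^2\lesssim f\cdot(1-Q_0)f .
\]
Hence $\mathcal L\lesssim1-Q$, and $((1-Q)^{-1})_{aa}\lesssim R$. For $q\in[-1,1]$ we have $\theta_0-tq\ge\max\{\theta_t,(1-q)/2\}$. So $\Theta_t^2\le2\theta_t^{-1}(1-Q)^{-1}$ on $\one^\perp$, which gives the third bound. Adding the constant mode gives $|\Theta_te_a|^2\lesssim\eta_t^{-1}(R+(L^d\eta)^{-1})$. Also $|\Theta_te_a|^2\lesssim(\eta_t\eta)^{-1}$. The smaller of the two is $O(B/\eta_t)$.

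(3) The same spectral bound gives $\cN_t\le2/\theta_t$. The other claims follow from \eqref{cmp}, from $\Theta_t\gtrsim1$, and from the identities
\[
\theta_t^{-1}-K_t=\theta_t^{-1}\big(\theta_t(1-Q_0)+t(1-Q)\big)\Theta_t,\qquad J_t^2=t\theta_t+\theta_t^2(1-Q)^{-1}\ \text{ on }\one^\perp .
\]

(4) We have $J_t\Theta_t=(\theta_t\Theta_t)^{1/2}(1-Q)^{-1/2}$, and $\theta_t\Theta_t=(1+t\theta_t^{-1}(1-Q))^{-1}$ decreases in $t$. Lastly, $U_{s,t}^{-2}=(\theta_s/\theta_t)(1-(t-s)Q\Theta_s)$ has norm at most $2\theta_s/\theta_t$.
\end{proof}

\end{document}
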